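# Fully Dynamic Exact Maximum Flow in Subquadratic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We maintain an exact maximum $s$–$t$ flow and a minimum $s$–$t$ cut in an $n$-vertex directed multigraph under edge insertions and deletions, in $O(n^{1.858})$ worst-case time per update. The algorithm is randomized and works against an adaptive adversary. To our knowledge, no $O(n^{2-\varepsilon})$ bound was known, even for the flow value alone in simple directed graphs with amortized time. As consequences, we explicitly maintain a maximum bipartite matching in subquadratic time, and we answer a question of Saranurak and Wang for dense multigraphs.

## 1. Introduction

Let $V$ be a set of $n$ vertices with fixed terminals $s\ne t$. Each ordered pair of distinct vertices has a nonnegative integer capacity bounded by a polynomial in $n$. An **update** raises or lowers one capacity by 1. Equivalently, it inserts or deletes one edge of a unit-capacity directed multigraph. We write $m$ for the number of edges, and $\tilde O,\tilde\Omega$ hide polylogarithmic factors in $n$.

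### Previous results

The best known fully dynamic algorithm for directed graphs searches the residual graph after each update; see Gupta and Khan [GK18]. This takes linear time, which is $\Theta(n^2)$ on dense graphs. Faster algorithms cover restricted settings.

- **Updates of one kind.** Goranci and Henzinger [GH23] handle insertions into unweighted undirected graphs in $\tilde O(n^{5/2})$ total time. In August 2026, Goranci et al. [GKP+26] wrote that beyond this setting they knew of no exact dynamic algorithm that improves on recomputation. For simple directed graphs, total time $mn^{1+o(1)}$ is known under insertions only or deletions only; see [SW26].
- **Unit vertex capacities.** The value of such a flow, and the size of a maximum matching, can be maintained in $O(n^{1.41})$ time [San07, BNS19]. Van den Brand, Kumar and Zhang [BKZ26] also maintain the vertex set of a maximum matching. For the edges of a maximum bipartite matching $M$, their bound is $O(|M|^2)$.
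- **Few updates.** Choudhary, Kumar and Saggi [CKS26] give an oracle for the flow value after $k$ updates. It stores a matrix of dimension $\Theta(kn)$, so rebuilding it every $k$ updates does not give subquadratic time.

Subquadratic dynamic path reporting is also known [KMS22]. It does not suffice here, because one augmentation can reverse $n-1$ residual arcs.

### New results

Fix a constant $\tau\in[19/9,5/2)$ such that one algorithm multiplies $n\times n$ matrices in $O(n^\tau)$ operations over every sufficiently large prime field.

**Theorem 1.** There is a Monte Carlo algorithm that explicitly maintains an integral maximum $s$–$t$ flow and a minimum $s$–$t$ cut, with initialization time $\tilde O(n^\tau)$ and worst-case update time
$$\tilde O\big(n^{4(\tau+1)/7}\big).$$
It is correct with high probability over any polynomial number of updates, even if each update depends on all previous outputs.

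The recent bound $\omega\le 9/4$ over $\mathbb C$ [Ope26] permits every $\tau>9/4$. Indeed, $\omega$ depends only on the characteristic [BCS97, Chapter 15], and a fixed bilinear algorithm over $\mathbb Q$ works modulo every large prime. The update time is then $O(n^{13/7+\varepsilon})$, which is $O(n^{1.858})$. The earlier bound $\omega<2.3714$ [ADV+25] already gives $O(n^{1.927})$.

Fast matrix multiplication appears necessary. Under the Boolean matrix multiplication conjecture, even fully dynamic $s$–$t$ reachability has no combinatorial algorithm with truly subcubic preprocessing and truly subquadratic operations [AV14].

Section 6 gives the consequences for matching and for the question of Saranurak and Wang [SW26].

### The idea

Our method resembles the basis algorithm of [BKZ26]. That algorithm grows an object greedily and tests all candidates at once through a random linear combination $Av$. It never computes this product from scratch, and its cost depends on a rank instead of the dimension.

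Our setting is graph search. Let $R$ be the set reached so far and $A$ a generic adjacency matrix. The out-neighbours of $R$ form the support of $yA$, for a generic vector $y$ with support $R$. For arbitrary $R$, this product is too expensive.

Suppose, however, that the residual graph is only $k$ operations away from a preprocessed snapshot. The two graphs may differ in $kn$ arcs. We show that once $R$ is closed under a small set of arcs, it can be described inside the snapshot by source vertices and **at most $k$ failed arcs**. Taking $y$ to be the generating vector of walks from these sources makes the product available through a correction of rank $O(k)$.

To use this description, we order the vertices so that few arcs point backward, and we search in that order.

## 2. The search problem and our tools

A **network** $c$ assigns polynomially bounded nonnegative integers to the ordered pairs of distinct vertices. Its **arcs** are the pairs with positive value. For disjoint $X,Y$, let $c(X,Y)=\sum_{x\in X,y\in Y}c(x,y)$, and write $\bar X=V\setminus X$. An **operation** is one of the following, provided all values remain nonnegative.

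- A *unit change* adds $\pm1$ to one value.
- A *push* along a simple path subtracts 1 from $c(u,v)$ and adds 1 to $c(v,u)$, for every arc $(u,v)$ of the path.

**Theorem 2.** Let $k$ be an integer with $n^{2/7}\le k\le n^{1/2}$, and put $\rho=(n/k^2)^{1/3}$. A network $c$ can be preprocessed in time $\tilde O(n^\tau+n^2\rho)$ to answer the following query in time $\tilde O((nk)^{4/3})$.

The query gives vertices $a,b$ and at most $k$ operations that turn $c$ into a network $c'$. The answer is the set of vertices reachable from $a$ in $c'$, together with a simple $a$–$b$ path if one exists. With high probability, polynomially many adaptive queries are all answered correctly.

Put $d=k^2\rho$. We will use
$$n=k^2\rho^3=d\rho^2,\qquad 1\le\rho^2\le k,\qquad nd=(nk)^{4/3}.\tag{1}$$
We assume throughout that $n$ is large, and we use the following known results.

- **Static flow** [BLL+21]. With polynomially bounded integer capacities, an integral maximum flow on at most $\sigma$ vertices can be computed with high probability in $\tilde O(\sigma^2)$ time.
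- **Dynamic trees** [ST83]. These support linking, cutting, path addition and path minimum in logarithmic time. Using them, all directed cycles of a flow on $\mu$ arcs can be cancelled in $\tilde O(\mu)$ time.
- **The cut-matching game** [KRV09]. On an even number $\nu$ of vertices, a randomized player proposes a bisection in each round, in $\tilde O(\nu)$ time. It receives an arbitrary perfect matching across that bisection. After $O(\log^2\nu)$ rounds, with high probability, every set $X$ is crossed by at least $\frac12\min(|X|,\nu-|X|)$ of the received pairs, counted with multiplicity.

We also need the standard algebraic oracle for reachability under failures [San04, BS19], in the following form.

**Lemma 3.** A digraph $D$ on $2n$ vertices can be preprocessed in $O(n^\tau)$ time to support two tasks on a source set $S$.

1. Empty $S$, or add a vertex to it, in $O(n)$ time.
2. Given a set $F$ of at most $2k$ arcs and a vertex set $T$, report the vertices of $T$ reachable from $S$ in $D-F$, in $O(k^3+k|T|)$ time.

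Each fixed query is answered correctly with high probability.

*Proof.* Give every arc $e$ a variable $x_e$. Let $A$ and $A_F$ be the resulting adjacency matrices of $D$ and $D-F$. The determinants of $I-A$ and $I-A_F$ have constant term 1.

As a power series, coordinate $v$ of $\mathbf 1_S^\top(I-A_F)^{-1}$ is the sum of the monomials of all walks from $S$ to $v$ in $D-F$. A simple path to $v$ shares its monomial with no other walk to $v$. So the coordinate is nonzero exactly when $v$ is reachable. Its product with $\det(I-A_F)$ is a polynomial of degree at most $2n$.

Substitute random elements of $\mathbb F_p$, where $p=\Theta(n^C)$ is prime and $C$ is a large constant. By the Schwartz–Zippel lemma, both determinants and all nonzero coordinates stay nonzero with probability $1-O(n^2/p)$.

Precompute $N=(I-A)^{-1}$ in $O(n^\tau)$ time [BH74], and maintain $y=\mathbf 1_S^\top N$. Write $I-A_F=(I-A)+UW^\top$, where each $e=(u,v)\in F$ contributes a column $x_e\mathbf e_u$ to $U$ and a column $\mathbf e_v$ to $W$. The Woodbury identity gives
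$$\mathbf 1_S^\top(I-A_F)^{-1}=y-yU\,(I+W^\top NU)^{-1}\,W^\top N.$$
Every entry of $yU$, $W^\top NU$ and $W^\top N$ is available in constant time. Solve the small linear system in $O(k^3)$ time, then evaluate each coordinate in $T$ in $O(k)$ time. ∎

## 3. Ordering the snapshot

For $P\subseteq V$, let $q(P)=\lceil\sqrt{d|P|}\,\rceil$. For an ordered partition $V_1,\dots,V_r$, write $V_{<j}=\bigcup_{i<j}V_i$, and similarly $V_{\le j}$ and $V_{\ge j}$.

**Lemma 4.** In $\tilde O(n^2\rho)$ time we can compute, with high probability, an ordered partition of $V$ into **pieces** $V_1,\dots,V_r$ and a set $H$ of arcs of $c$ such that:

- **(a)** $r=\tilde O(\rho^2)$.
- **(b)** $c(V_{\ge j},V_{<j})=\tilde O(k\rho)$ for every $j$.
- **(c)** $|H|=\tilde O(nk\rho)$.
- **(d)** If $P$ is a piece and $X\subseteq P$ satisfies $\min(|X|,|P\setminus X|)>q(P)$, then the arcs of $H$ from $X$ to $P\setminus X$ have total capacity greater than $k$.

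Property (d) is a form of unbreakability, which [HSW25] uses for directed fault-tolerant preservers. Vertex orders from expander decompositions guide augmenting paths in [BBST24]. Our proof uses the cut-matching game with routing in both directions [Lou10] and with fake pairs [CGL+20].

*Proof.* We process sets recursively, starting with $V$. A set $P$ with $|P|\le d$ becomes a piece. For such a piece, (d) is vacuous.

Now let $\sigma=|P|>d$ and $q=q(P)$. Add an isolated dummy vertex if $\sigma$ is odd, and let $\nu$ be the resulting number of vertices. Play the cut-matching game on them, with $L=O(\log^2 n)$ bounding the number of rounds. Since $\nu\ge n^{4/7}$, high probability in $\nu$ is high probability in $n$. Set
$$z=\Big\lfloor\frac{q}{16L}\Big\rfloor,\qquad \gamma=\Big\lfloor\frac{q}{16Lk}\Big\rfloor.$$
As $q/k\ge k\ge n^{2/7}$, both are positive, with $z=\tilde\Omega(q)$ and $\gamma=\tilde\Omega(q/k)$.

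For each proposed bisection $(P_1,P_2)$, solve two maximum flow problems inside $P$ with capacities $\gamma c$. In the first, every vertex of $P_1$ can supply one unit and every vertex of $P_2$ can absorb one unit. In the second, the roles are exchanged.

**Case 1: some flow has value less than $\nu/2-z$.** By symmetry, suppose it is a flow from $P_1$ to $P_2$. The source side $X$ of a minimum cut satisfies
$$|P_1\setminus X|+|P_2\cap X|+\gamma\,c(X,P\setminus X)<\nu/2-z.$$
Hence both $|P_1\cap X|$ and $|P_2\setminus X|$ exceed $z+\gamma\,c(X,P\setminus X)$. After discarding the dummy,
$$\min(|X|,|P\setminus X|)\ge z+\gamma\,c(X,P\setminus X).\tag{2}$$
Recurse on both sides, placing $P\setminus X$ before $X$.

**Case 2: every flow has value at least $\nu/2-z$.** Then $P$ becomes a piece. In each round, we answer the cut player as follows.

First make the two flows sparse. Cancel their directed cycles. Then, for each flow, insert the arcs that are neither empty nor saturated into an undirected dynamic forest, one at a time. When an arc closes a cycle, shift flow around the cycle until some arc becomes empty or saturated, and drop such arcs from the forest. This takes $\tilde O(\sigma^2)$ time. It preserves integrality and vertex balances, and it does not enlarge the support.

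Each flow now consists of at most $\sigma$ simple paths carrying one unit each. It therefore saturates at most $\sigma^2/\gamma$ arcs, and it uses fewer than $\sigma$ other arcs. Its support has size
$$\sigma+\sigma^2/\gamma=\tilde O\big(\sigma k\sqrt{\sigma/d}\big)=\tilde O(\sigma k\rho).$$
When $P$ becomes a piece, put all these supports into $H$. Summing over pieces proves (c).

The paths of each flow define a directed partial matching across the bisection. Complete it with at most $z$ arbitrary *fake* pairs. Give the cut player the matching from $P_1$ to $P_2$.

To prove (d), consider the union of the directed matchings in both directions. In this multigraph, every vertex has equal in-degree and out-degree. A set $X$ as in (d) is crossed by more than $q/2$ pairs, so more than $q/4$ pairs leave it. At most $2Lz\le q/8$ pairs are fake. Thus more than $q/8$ flow paths cross from $X$ to $P\setminus X$ along arcs of $H$. An arc $e$ carries at most $2L\gamma\,c(e)$ paths in total. The crossing capacity therefore exceeds $q/(16L\gamma)\ge k$.

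**The recursion.** By (2), each side of a split has $\tilde\Omega(d)$ vertices. This proves (a).

Consider a root-to-leaf path with set sizes $\sigma_0>\dots>\sigma_h$. Let $c_i$ be the value $c(X,P\setminus X)$ at its $i$th split. The side that the path does not follow has $\sigma_i-\sigma_{i+1}$ vertices, so (2) gives
$$\sum_{i<h}\Big(1+\frac{c_i}{k}\Big)\le\tilde O(1)\sum_{i<h}\frac{\sigma_i-\sigma_{i+1}}{\sqrt{d\sigma_i}}\le\tilde O(1)\sum_{i<h}\frac{2(\sqrt{\sigma_i}-\sqrt{\sigma_{i+1}})}{\sqrt d}=\tilde O(\rho).$$
So the depth is $\tilde O(\rho)$. Each level costs $\tilde O(n^2)$, which gives the running time.

Finally, take an arc from $V_{\ge j}$ to $V_{<j}$. The set whose split separates its ends is a union of consecutive pieces, so it contains $V_j$. The arc is therefore counted in some $c_i$ on the path to the leaf $V_j$. Since $\sum_i c_i=\tilde O(k\rho)$, (b) follows. ∎

## 4. Proof of Theorem 2

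### 4.1 Preprocessing and notation

Apply Lemma 4 to $c$. A pair $(u,v)\in V_i\times V_j$ is **forward**, **internal** or **backward** according as $i<j$, $i=j$ or $i>j$. Call the arcs of $c$ **old**. Let $B$ be the set of old backward arcs. By Lemma 4(a,b), $|B|=\tilde O(k\rho^3)$.

Build a digraph $D$ on $V$ and a second copy $\{\hat v:v\in V\}$. It contains all old arcs outside $B$. For every old forward arc $(u,v)$, it also contains the copy $(u,\hat v)$. A similar use of copies to isolate the last arc of a path appears in [KMS22]. Preprocess $D$ by Lemma 3. This completes the preprocessing within the stated time.

Now fix a query. Its operations alter $O(kn)$ entries. We record these changes in $O(kn)$ time and undo them after the query. Call a pair

- **current** if $c'>0$ on it;
- **raised** if $c'>c$ on it;
- **dead** if it is old but not current.

Let $Z$ consist of $a$, the two ends of every unit change, and the two ends of every pushed path. Then $|Z|\le2k+1$. Put $\Delta=c'-c$.

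**Lemma 5.**

1. $|\Delta(X,\bar X)|\le k$ for every $X\subseteq V$.
2. If $Y\cap Z=\emptyset$, then $\Delta(\bar Y,Y)=0$, and $\Delta(y,x)=-\Delta(x,y)$ for all $y\in Y$ and $x\ne y$.

*Proof.* A push changes the capacity leaving a set by the number of times the path enters the set minus the number of times it leaves. This difference has absolute value at most 1. It is 0 if both ends of the path lie on the same side. A push also changes opposite pairs by opposite amounts. A unit change alters any cut by at most 1, and it touches no pair with an end outside $Z$. ∎

### 4.2 Closed sets

The search grows a set $R$, starting from $\{a\}$. Every further vertex joins $R$ as the head of a current arc from a vertex already in $R$.

We follow only **marked** arcs explicitly. At the start, mark $H$, $B$ and all raised arcs. For each piece $P$, with $q=q(P)$, also apply two rules.

- **(M1)** When one of the first $q$ vertices of $P$ to join $R$ does so, mark its first $q+k+1$ old internal out-arcs.
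- **(M2)** At the first moment when $|P\setminus R|\le q$, possibly at the start, mark the first $q+k+1$ old internal in-arcs of every vertex of $P\setminus R$.

If a vertex has fewer such arcs, mark all of them. Since $q(P)^2\le4d|P|$, these rules mark $O(nd+nk)$ arcs. In total, $\tilde O(nd)$ arcs are marked.

To **close** $R$, repeatedly add the head of a marked current arc leaving $R$, applying the two rules along the way. We call $R$ **closed** when no such arc remains. Each marked arc is examined when it is marked and when its tail joins $R$. So all closing steps of a query take $\tilde O(nd)$ time together.

The next lemma describes a closed set in terms of the snapshot.

**Lemma 6.** Let $R$ be closed. Let $F$ be the set of dead arcs leaving $R$. Let $S$ be the set of vertices of $R$ that lie in $Z$ or are heads of arcs in $B$.

1. The total $c$-capacity of $F$ is at most $k$. In particular, $|F|\le k$.
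2. Every current arc leaving $R$ is an old forward arc.
3. Every vertex of $R$ is reachable from $S$ by a path inside $R$ that uses only old arcs outside $B$.

*Proof.* (1) Raised arcs are marked and current, so none leaves $R$. Thus $c-c'\ge0$ on every pair leaving $R$. These differences sum to at most $k$ by Lemma 5(1), and they equal $c$ on $F$.

(2) A current arc leaving $R$ is unmarked. It is therefore not raised, so it is old, and it is not in $B$. It remains to rule out internal arcs.

Fix a piece $P$, and put $X=R\cap P$ and $q=q(P)$. Every marked old arc leaving $R$ belongs to $F$. So the arcs of $H$ from $X$ to $P\setminus X$ have total $c$-capacity at most $k$. By Lemma 4(d), either $|X|\le q$ or $|P\setminus X|\le q$.

Suppose $|X|\le q$. Then (M1) was applied to every $u\in X$. Among the marked old internal out-arcs of $u$, at most $q$ end in $X$, and at most $k$ end outside $X$. This is fewer than $q+k+1$, so all old internal out-arcs of $u$ are marked.

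Suppose instead that $|P\setminus X|\le q$. The same count with (M2) shows that all old internal in-arcs of every $v\in P\setminus X$ are marked.

In both cases, every old arc from $X$ to $P\setminus X$ is marked, and hence is not current.

(3) Let $Y$ be the set of vertices of $R$ that cannot be reached from $Z\cap R$ by old arcs inside $R$. Then $Y\cap Z=\emptyset$ and $c(R\setminus Y,Y)=0$.

Suppose $Y\neq\emptyset$. Since $a\notin Y$, the first vertex of $Y$ to join $R$ did so through a current arc from $R\setminus Y$. Hence $\Delta(R\setminus Y,Y)>0$. Both statements of Lemma 5(2) now give
$$\Delta(Y,\bar R)=-\Delta(\bar R,Y)=\Delta(R\setminus Y,Y)>0.$$
So a raised arc leaves $R$, a contradiction.

Thus every vertex of $R$ has an old path from $Z\cap R$ inside $R$. If the path uses $B$, keep only the part after its last arc in $B$. ∎

The paths in part (3) may use dead arcs inside $R$. This is harmless, because all vertices of $R$ are already known to be reachable. Only the dead arcs leaving $R$ have to be removed from the snapshot.

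### 4.3 Finding all out-neighbours in one piece

Say that $R$ is **complete below $j$** if no current arc goes from $R$ to $V_{<j}\setminus R$. Let $\hat F$ consist of the arcs of $D$ that belong to $F$ or are copies of arcs in $F$. For closed $R$, we have $|\hat F|\le2k$.

**Lemma 7.** Let $R$ be closed and complete below $j$, and let $v\in V_j\setminus R$. There is a current arc from $R$ to $v$ if and only if $\hat v$ is reachable from $S$ in $D-\hat F$.

*Proof.* Let $(u,v)$ be current with $u\in R$. By Lemma 6(2), it is an old forward arc. It is not dead, so $(u,\hat v)$ lies in $D-\hat F$. Lemma 6(3) gives a path in $D$ from $S$ to $u$. This path stays inside $R$, so it avoids $\hat F$.

Conversely, take a path from $S$ to $\hat v$ in $D-\hat F$. Copies have no out-arcs, so $\hat v$ is its only copied vertex. Replace $\hat v$ by $v$. The result is a walk of old arcs that avoids $F$ and $B$ and ends with a forward arc. All its vertices except the last therefore lie in $V_{<j}$.

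The walk starts in $R$ and ends outside $R$. Its first arc leaving $R$ is not in $F$, so it is current. By completeness, the head of this arc is not in $V_{<j}$. Hence the head is $v$. ∎

### 4.4 The search

Start with $R=\{a\}$, close it, and set a pointer $j=1$. While $j\le r$, perform the following **round**.

1. Using Lemmas 3 and 7, find all $v\in V_j\setminus R$ that have a current arc from $R$.
2. Add these vertices to $R$, and close $R$.
3. Let $i$ be the smallest index of a piece that gained a vertex in this round, or $i=j$ if none did. Set $j\leftarrow i+1$.

Note that $i\le j$ in step 3.

**Correctness.** We claim that $R$ is closed and complete below $j$ between rounds. This holds initially.

Consider a round with pointer $j$ that turns $R$ into $R'$. Suppose a current arc $(u,v)$ goes from $R'$ to $V_{\le i}\setminus R'$. It is forward by Lemma 6(2), so $u\in V_{<i}$. Those pieces gained no vertex, so $u\in R$. Since $R$ was complete below $j$ and $i\le j$, we must have $v\in V_j$. But then step 1 found $v$, a contradiction. This proves the claim.

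When $j=r+1$, no current arc leaves $R$. So $R$ is exactly the set reachable from $a$ in $c'$.

**Lemma 8.** For each $j$, there are $\tilde O(k\rho)$ rounds with pointer $j$.

*Proof.* Before each repeated occurrence of $j$, and no earlier than the previous occurrence, some round moves the pointer from a value at least $j$ to a value at most $j$. That round adds a vertex of $V_{<j}$. Let $x$ be the first such vertex, and let $(u,x)$ be the current arc through which it joined.

At the start of the round, $R$ was complete below $j$. So $u$ also joined during this round. By the choice of $x$, we have $u\in V_{\ge j}$. Charge the repetition to $(u,x)$.

Each vertex joins only once, so different repetitions of $j$ are charged to different arcs. By Lemmas 5(1) and 4(b), the number of these arcs is at most
$$c'(V_{\ge j},V_{<j})\le c(V_{\ge j},V_{<j})+k=\tilde O(k\rho).\tag{3}$$
This proves the lemma. ∎

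**Running time.** There are four costs, each $\tilde O(nd)$ by (1).

- Closing takes $\tilde O(nd)$ time in total.
- We keep $F$ as a linked list. When a vertex joins $R$, we scan its incident dead arcs. This takes $O(kn)$ time in total.
- The set $S$ only grows, and it has $\tilde O(k\rho^3)$ elements. Adding them to the oracle takes $\tilde O(nk\rho^3)\le\tilde O(nk^2\rho)$ time.
- By Lemma 8, the oracle queries take time
$$\tilde O(k\rho)\sum_{j=1}^r\big(k^3+k|V_j|\big)=\tilde O\big(k^4\rho^3+nk^2\rho\big)=\tilde O(nd).$$

### 4.5 Reporting a path

Record the order in which vertices join $R$. If $b\in R$, trace backward from $b$. For a vertex added by closing, use the arc that added it. For a vertex $v$ added in step 1, scan $V$ for the first vertex $u$ that joined before $v$, lies in an earlier piece, and has $c'(u,v)>0$. Such a vertex exists by Lemma 6(2).

Joining times strictly decrease along the trace, so it yields a simple current path from $a$ to $b$. Each scan takes $O(n)$ time and produces a forward arc of this path.

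Fix a boundary between consecutive pieces. The number of forward crossings of this boundary exceeds the number of backward crossings by at most one. By (3), there are $\tilde O(k\rho)$ backward crossings. Summing over boundaries, the path has $\tilde O(k\rho^3)$ forward arcs. The scans therefore take $\tilde O(nk\rho^3)\le\tilde O(nd)$ time.

### 4.6 Adaptive queries

The guarantees of Lemma 4 concern only $c$, so they hold for all queries at once. Given the decomposition and the oracle's answers, the search is deterministic.

Consider an ideal execution in which the oracle of Lemma 3 is always right. Its outputs and oracle queries are independent of the random field elements, even if an adversary chooses each query from the previous outputs. By a union bound, with high probability the real oracle answers all of these queries correctly. In that event, the real and ideal executions coincide by induction. This proves Theorem 2. ∎

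## 5. Proof of Theorem 1

Write $\mathrm{cap}$ for the input capacities. Store an integral maximum flow as a skew-symmetric table $f\le\mathrm{cap}$, with residual network $c_f=\mathrm{cap}-f$. Sending one unit along a simple residual path is a push on $c_f$. Compute the initial flow statically.

**Increasing $\mathrm{cap}(u,v)$.** Make the unit change. The optimum rises by at most 1. Search from $s$, and push along an $s$–$t$ path if one exists.

**Decreasing $\mathrm{cap}(u,v)$.** If $c_f(u,v)>0$, make the unit change. The flow remains feasible and maximum.

Otherwise $f(u,v)=\mathrm{cap}(u,v)\ge1$, so $(v,u)$ is a residual arc. Search from $u$.

*If $v$ is reached,* push along a $u$–$v$ path and then along $(v,u)$. Together these pushes form a circulation. The flow value is unchanged and $c_f(u,v)$ is now 1. Make the unit change.

*If $v$ is not reached,* let $R$ be the set reachable from $u$, and let $Q$ be the set of vertices that can reach $v$. These sets are disjoint. No residual arc leaves $R$, so
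$$f(R,\bar R)=\mathrm{cap}(R,\bar R)\ge1.$$
Flow conservation then forces $s\in R$ and $t\notin R$. Thus $R$ is a minimum cut crossed by $(u,v)$, and the update lowers the optimum by 1. In the same way, $f(\bar Q,Q)\ge1$ forces $t\in Q$.

Find a $t$–$v$ path, which lies in $Q$, and a $u$–$s$ path, which lies in $R$. Joined by $(v,u)$, they form a simple residual path from $t$ to $s$. Push along it and make the unit change. The flow value drops by exactly 1, so the flow is maximum.

After every update, one more search from $s$ returns a minimum cut. Each update thus uses at most three operations and $O(1)$ searches, and it changes $O(n)$ entries of $f$.

**Rebuilding.** Split the updates into blocks of length $\lfloor k/6\rfloor$. During each block, apply the preprocessing of Theorem 2 to the residual network as it stood at the start of that block. Use fresh randomness, and spread the work evenly over the block. This background job builds its snapshot from the previous snapshot and a log of operations, in $O(n^2)$ time.

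Use the resulting structure during the next block. The first block uses a structure built at initialization. Every search is then at most $k$ operations away from the snapshot it uses. The argument of Section 4.6 applies to the whole execution, with all oracles made ideal together. We abort any computation that exceeds its time bound, which can happen only after a failure.

The worst-case update time is
$$\tilde O\Big((nk)^{4/3}+\frac{n^\tau+n^2\rho}{k}\Big).$$
Take $k=\lceil n^{(3\tau-4)/7}\rceil$, which lies in the range of Theorem 2. Then $\rho\le n^{(5-2\tau)/7}\le n^{\tau-2}$, because $\tau\ge19/9$. So preprocessing takes $\tilde O(n^\tau)$ time, and both terms above are $\tilde O(n^{4(\tau+1)/7})$. ∎

## 6. Consequences and limits

**Corollary 9.** Under edge insertions and deletions, each of the following can be maintained explicitly with the guarantees of Theorem 1:

- a maximum matching of a bipartite graph;
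- a maximum family of internally vertex-disjoint $s$–$t$ paths in a directed graph;
- a maximum $s$–$t$ flow in an undirected multigraph.

*Proof.* The textbook reductions to directed flow use $O(n)$ vertices and turn each edge update into at most two updates. The required object is read off the integral flow. ∎

The first item answers, for bipartite graphs, the question in [BKZ26] of maintaining the matching itself in subquadratic time.

Saranurak and Wang [SW26] consider unit-capacity multigraphs under insertions only or deletions only. They ask whether maximum flow admits total update time $O(m^{2-\varepsilon})$, or a conditional $m^{2-o(1)}$ lower bound. The answer depends on the density.

Theorem 1 gives total time $O(mn^{1.858})$ for $m\ge n$ updates. This is $O(m^{1.994})$ for $n^{1.87}\le m\le n^{O(1)}$, and it is $O(m^{1.929})$ for $m=\Theta(n^2)$.

For unrestricted density, their own gadget gives a lower bound from the *cycle hypothesis* [AHR+19]. This hypothesis states that for every $\varepsilon>0$ there is an $\ell$ such that no randomized algorithm detects directed $\ell$-cycles in $m$-edge graphs in $O(m^{2-\varepsilon})$ time.

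**Proposition 10.** Under the cycle hypothesis, for no $\varepsilon>0$ can the maximum flow value be maintained under $m$ insertions into an arbitrary unit-capacity directed graph in total time $O(m^{2-\varepsilon})$.

*Proof.* Take an $\ell$-cycle instance without isolated vertices. Colour its vertices uniformly at random by $\mathbb Z_\ell$, and keep only the arcs from a colour $i$ to colour $i+1$. Redirect every arc entering a vertex $v$ of colour 0 to a new copy $v'$. A path from $v$ to $v'$ gives an $\ell$-cycle. Conversely, a fixed $\ell$-cycle gives such a path with probability at least $\ell^{-\ell}$.

Insert this graph, with new terminals $s,t$. Test each $v$ of colour 0 as in [SW26]: insert $(s,v)$ and $(v',t)$, read the flow value, and then insert $(v,t)$ and $(s,v')$. A finished test adds exactly 2 to every $s$–$t$ cut. After $i$ finished tests, the value read is therefore $2i+1$ if $v$ reaches $v'$, and $2i$ otherwise.

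This uses $O(m)$ insertions. A number of repetitions depending only on $\ell$ gives constant success probability. ∎

Theorem 1 allows large capacities but changes them by one unit at a time. It does not give subquadratic time for inserting an edge of arbitrary capacity in a single step. That problem remains open. By the reduction of [SW26], solving it in $O(n^{2-\varepsilon})$ time per update would solve directed all-pairs maximum flow in $O(n^{4-\varepsilon})$ time.
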